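\documentclass[fontsize=11pt,english]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
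\newcommand{\fU}{\mathfrak{U}}
\newcommand{\Om}{\widehat{\Omega}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\an}{\mathrm{an}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title{A uniformisation theorem in $p$-adic Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a $p$-adic analogue of the theorem which recognises complex ball quotients by a maximal variation of Hodge structure. Let $X$ be a canonically polarised $p$-adic variety of dimension $d$ with semistable reduction. Suppose that $X$ carries a semistable local system of rank one over a division algebra of degree $d+1$, with the Hodge type of Drinfeld's moduli problem. We express the degree of its Hodge bundle as a sum of squares over the dual complex of the special fibre, and we bound it by a Milnor--Wood inequality. If the base field is unramified over the centre of the algebra, equality forces $X$ to be a quotient of Drinfeld's symmetric space. For $d\geq 2$, it follows that $X$ is commensurable with a Shimura variety, although all hypotheses are local. Over a ramified quadratic extension, we construct maximal local systems on curves whose holonomy is not discrete.
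\end{abstract}

\tableofcontents

\section{Introduction}

Over the complex numbers, a variation of Hodge structure can determine the variety on which it lives. The model for this phenomenon is the following theorem. It is contained in work of Corlette \cite{Corlette} and Simpson \cite{Simpson}; for curves, it is a case of the Milnor--Wood inequality and of Goldman's description of the case of equality \cite{Goldman}.

\begin{thm}
\label{thm:complex}
Let $X$ be a smooth projective complex variety of dimension $d$ with ample canonical bundle. Let $\lambda$ be the Hodge line bundle of a polarised complex variation of Hodge structure on $X$ with Hodge numbers $(1,d)$. Then
\[
(d+1)^d\,c_1(\lambda)^d\leq K_X^d\;,
\]
and equality holds if and only if the period map identifies the universal cover of $X$ with the unit ball.
\end{thm}

In $p$-adic geometry, the role of variations of Hodge structure is played by crystalline and semistable local systems. A great deal is known about their cohomology, from the work of Faltings \cite{Faltings} to Hauck's thesis \cite{Hauck}, where crystalline local systems are studied through prismatic $F$-gauges, as candidates for families of $p$-adic motives. That point of view is our starting point, but our question goes in the other direction: what does the existence of such a coefficient object say about the variety?

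The ball has a $p$-adic counterpart as well, namely Drinfeld's space $\Omega$, the complement in $\PP^d$ of all hyperplanes defined over a finite extension $F$ of $\Q_p$. Its compact quotients were constructed by Mustafin \cite{Mustafin} and Kurihara \cite{Kurihara}. The theorems of \v{C}erednik \cite{Cerednik}, Drinfeld \cite{Drinfeld}, Rapoport--Zink \cite{RZ} and Varshavsky \cite{Varshavsky} identify certain Shimura varieties with such quotients; see \cite{ShenWu} for recent work on the uniformisation of Shimura varieties. In these theorems the discrete group is supplied in advance by a reductive group over a number field. Outside the Shimura setting, Mochizuki \cite{Mochizuki} and Lan--Sheng--Yang--Zuo \cite{LSYZ} attach uniformising local systems to canonical lifts of ordinary curves, and Xu--Zhu \cite{XuZhu} attach $p$-adic representations and a Hodge--Tate period map to rank two nilpotent Higgs bundles on curves. These results do not present the curve as a quotient by a discrete group.

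Our aim is to prove an analogue of Theorem \ref{thm:complex} in every dimension, in which the discrete group is produced from the local system alone. Put $n=d+1$, let $q$ be the cardinality of the residue field of $F$, and let $D$ be the central division algebra over $F$ of invariant $-1/n$. Let $K$ be a finite extension of the completed maximal unramified extension $\breve F$ of $F$, and put $e=[K:\breve F]$. Let $X$ be a smooth projective variety of dimension $d$ over $K$ with a strictly semistable model.

We consider semistable local systems $\LL$ on $X$ whose stalks are $D$-modules of rank one and whose Hodge filtration has the same shape as for Drinfeld's special formal modules. We say that these are \emph{of Drinfeld type}, see Definition \ref{def:type}. Such an $\LL$ determines a flat bundle $H$ of rank $n$ with a line subbundle $\lambda$, and we call
\[
\tau(\LL)\coloneqq c_1(\lambda)^d
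\]
its \emph{Toledo invariant}.

A point of the special fibre which lies on $n$ components will be called a \emph{corner}. Corners correspond to the top-dimensional simplices of the dual complex. As we will see, the period map of $\LL$ sends each of these simplices affinely into a chamber of the Bruhat--Tits building of $\PGL_n(F)$. We write $m_y\in\Z_{\geq0}$ for the absolute value of the Jacobian determinant of this affine map at the corner $y$, see Definition \ref{def:mult}. Our first result is a mass formula in the spirit of Deuring's, together with a Milnor--Wood inequality.

\begin{thm}[Theorem \ref{thm:mass}]
\label{thm:intro-mass}
For every local system $\LL$ of Drinfeld type on $X$, we have
\[
\tau(\LL)=\frac{(q-1)^n}{q^n-1}\cdot\frac{1}{e^d}\sum_y m_y^2\;.
\]
If $K_X$ is ample, then $n^d\,\tau(\LL)\leq K_X^d$.
\end{thm}

We call $\LL$ \emph{maximal} if $K_X$ is ample and equality holds. The main theorem describes this case.

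\begin{thm}[Theorem \ref{thm:unif}]
\label{thm:intro-unif}
Let $K=\breve F$. If $X$ carries a maximal local system of Drinfeld type, then
\[
X^{\an}\cong\Gamma\backslash\Omega
\]
for a discrete, cocompact and torsion-free subgroup $\Gamma\subseteq\PGL_n(F)$. Conversely, for every discrete, cocompact and torsion-free $\Gamma\subseteq\SL_n(F)$, the variety $\Gamma\backslash\Omega$ has a strictly semistable model and carries a maximal local system of Drinfeld type.
\end{thm}

We stress that nothing is assumed about the components of the special fibre or about its dual complex, and that $\LL$ is not assumed to come from geometry. In higher dimension, the arithmeticity theorem of Margulis turns these local hypotheses into a global conclusion.

\begin{cor}[Corollary \ref{cor:arith}]
In the situation of Theorem \ref{thm:intro-unif}, assume that $d\geq2$. Then $X_{\overline K}$ has a finite \'etale cover in common with a connected component of a unitary Shimura variety.
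\end{cor}

The difficulty in Theorem \ref{thm:intro-unif} is as follows. In the complex case, the period map of a maximal variation is a local isometry of complete manifolds. It is therefore a covering, and the ball is simply connected. The $p$-adic period map of a maximal local system is \'etale too, but $\Omega$ has a great many \'etale covers. So we argue integrally. Weak admissibility and unique factorisation show that the period map extends to the given semistable model. We then contract the components on which it degenerates, using a theorem of Witaszek, and show that the resulting model is regular in codimension two. By purity of the branch locus, each remaining component is birational to a component of Deligne's model of $\Omega$. Thus we can use the simple connectedness of these components and of the building in place of that of the ball.

The hypothesis $K=\breve F$ cannot be dropped. Of course, after ramified base change one can pull back a maximal local system along a finite \'etale cover. But rigidity fails in a stronger sense, as a variant of Thurston's bending construction shows.

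\begin{thm}[Theorem \ref{thm:bend}]
\label{thm:intro-bend}
Let $p$ be odd and let $K$ be the quadratic extension of $\breve F$. There is a curve over $K$ with semistable reduction and a maximal local system of Drinfeld type on it whose holonomy group in $\PGL_2(F)$ is not discrete.
\end{thm}

Let us say what we do not prove. For $d\geq2$ and $K\neq\breve F$, we do not know whether the holonomy of a maximal local system is always discrete; the construction behind Theorem \ref{thm:intro-bend} works only for curves. Moreover, we assume throughout that a semistable model exists, which for $d\geq 2$ is not known to be achievable by extending $K$.

\bigskip

\textbf{Outline of the paper.} In Section \ref{sect:period}, we construct the period map and extend it to the semistable model. Section \ref{sect:mass} contains the proof of Theorem \ref{thm:intro-mass}, and Section \ref{sect:unif} that of Theorem \ref{thm:intro-unif} and its corollary. The example of Theorem \ref{thm:intro-bend} is constructed in Section \ref{sect:bend}.

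\bigskip

\textbf{Notations and conventions.} We keep the notation above, with $d\geq 1$. We write $\varpi$ and $\varpi_K$ for uniformisers of $F$ and $K$, put $k=\overline{\F}_p$ and $K_0=W(k)[\frac1p]$, and write $q=p^h$. Let $\sigma$ be the Frobenius of $\breve F$ over $F$ and let $F_n\subseteq\breve F$ be the extension of $F$ of degree $n$. Then $D$ is generated over $F_n$ by an element $\Pi$ with $\Pi^n=\varpi$ and $a\Pi=\Pi\sigma(a)$.

The variety $X$ is geometrically connected. Its model $\cX$ is a regular flat projective $\cO_K$-scheme whose special fibre $Y$ is a reduced divisor with strict normal crossings. We denote the $p$-adic completion of $\cX$ by $\fX$ and its relative dualising sheaf by $\omega_{\cX}$. The complete local ring at a closed point $y\in Y$ is written as
\[
R_y=\cO_K[[x_0,\dots,x_d]]/(x_0\cdots x_r-\varpi_K)\;.
\]
Thus $y$ is a corner if and only if $r=d$.

\section{The period map of a local system of Drinfeld type}
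\label{sect:period}

In this section, we attach to a local system of Drinfeld type a torsor over $\fX$ under the group $J\coloneqq\PGL_n(F)$, together with an equivariant map from this torsor to Deligne's formal model of $\Omega$.

\subsection{Recollections on Drinfeld's space}

We regard $\Omega$ as a rigid space over $K$ which parametrises lines in $F^n\otimes_F K$, and we write $\Om$ for the base change to $\cO_K$ of its standard formal model. We use the following facts, for which we refer to \cite{Mustafin}, \cite{Kurihara} and \cite[Ch.~3]{RZ}.

A chamber of the building of $J$ is given by a maximal chain of lattices of linear forms on $F^n$,
\[
\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_d\supset\Lambda_n=\varpi\Lambda_0\;.
\]
The corresponding affine chart of $\Om$ is the one on which the fractions $\ell/\ell'$ with $\ell\in\Lambda_i$ and $\ell'\in\Lambda_i\setminus\Lambda_{i+1}$ are integral. Choose $\ell_i\in\Lambda_i\setminus\Lambda_{i+1}$, and put $\ell_n=\varpi\ell_0$ and $z_i=\ell_{i+1}/\ell_i$. Then the chart is the open formal subscheme of
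\[
\Spf\cO_K\langle z_0,\dots,z_d\rangle/(z_0\cdots z_d-\varpi)
\]
obtained by inverting finitely many fractions $\ell/\ell_i$ with $\ell\in\Lambda_i\setminus\Lambda_{i+1}$.

The special fibre $\Om_k$ has strict normal crossings, and its dual complex is the building, which is simply connected. The component $B_v$ belonging to a vertex $v$ is an iterated blow-up of $\PP^d_k$. It contains
\[
c\coloneqq\frac{(q-1)(q^2-1)\cdots(q^n-1)}{(q-1)^n}
\]
corners, and the part of it which lies on no other component is the complement of all $\F_q$-rational hyperplanes in $\PP^d_k$. The dualising sheaf $\omega$ of $\Om$ is generated on a chart by $\dlog z_1\wedge\dots\wedge\dlog z_d$ and is ample on each $B_v$. Modulo any power of $p$, each chart is acted on trivially by an open subgroup of $J$.

Let $\Gamma\subseteq J$ be a cocompact subgroup in which no nontrivial element sends a vertex to itself or to a neighbour. Then $\Gamma\backslash\Om$ is the completion of a projective $\cO_K$-scheme $\cX_\Gamma$ with ample dualising sheaf, which is strictly semistable if $K=\breve F$. We write $X_\Gamma$ for its generic fibre. This applies to all discrete, cocompact and torsion-free subgroups of $\SL_n(F)$, and such subgroups exist by \cite{BorelHarder}.

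The following is a case of Kurihara's proportionality theorem \cite{Kurihara}.

\begin{lem}
\label{lem:beta}
We have $\omega^d\cdot B_v=\beta\coloneqq n^{d-1}\prod_{i=1}^d(q^i-1)$.
\end{lem}
\begin{proof}
Take $K=\breve F$ and $\Gamma\subseteq\SL_n(F)$ as above, with $s$ orbits of vertices. Let $\lambda$ be the tautological line bundle on $X_\Gamma$. Flat bundles have trivial rational Chern classes, so the Euler sequence shows that $X_\Gamma$ has total Chern class $(1-c_1(\lambda))^n$. Hence
\[
s\,(\omega^d\cdot B_v)=K_{X_\Gamma}^d=n^dc_1(\lambda)^d=(-1)^dn^{d-1}\chi(X_\Gamma)\;.
\]
The Euler characteristic $\chi(X_\Gamma)$ equals that of the smooth locus of the special fibre, which is $s\prod_{i=1}^d(1-q^i)$.
\end{proof}

\subsection{Local systems of Drinfeld type}

By a local system, we mean a $\Z_p$-local system on $X^{\an}$ up to isogeny. A local system $\LL$ is \emph{semistable} if it is associated with a locally free log $F$-isocrystal $\cE$ on the reduction of $\cX$, see \cite{Faltings} and \cite{DLMS}. By \cite{GuoYang}, it is equivalent to ask that its fibres at all classical points be semistable Galois representations. We need two features of $\cE$.
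\begin{enumerate}[label=(\roman*)]
\item Let $\Spf R\to\fX$ be a small affine chart and let $S\to R$ be its Breuil ring, with the Frobenius $\varphi$ which raises the coordinates to their $p$-th powers. Then $\cE(S)$ is a finite projective $S[\frac1p]$-module with a Frobenius isomorphism and a compatible logarithmic connection. Its base change to $R[\frac1p]$ is $D_{\dR}(\LL)$.
\item If a classical point $x$ specialises to $y\in Y$, then the fibre $\cE_y$, with the filtration coming from $D_{\dR}(\LL)_x$, is the weakly admissible module $D_{\st}(\LL_x)$.
\end{enumerate}

\begin{defi}
\label{def:type}
A local system \emph{of Drinfeld type} is a semistable local system $\LL$ with an action of $D$ such that:
\begin{enumerate}[label=(\roman*)]
\item the stalks of $\LL$ are $D$-modules of rank one;
\item the filtration on $D_{\dR}(\LL)$ jumps only in degrees $0$ and $1$;
\item the bundle $\Fil^1D_{\dR}(\LL)$ has rank $n$, and $F$ acts on it through $F\subseteq K$.
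\end{enumerate}
We let $H$ be the summand of $D_{\dR}(\LL)$ on which $F_n$ acts through $F_n\subseteq K$, and we put $\lambda=H\cap\Fil^1$.
\end{defi}

The flat bundle $H$ has rank $n$. As $\Pi$ permutes the $n$ summands belonging to the $F$-embeddings of $F_n$ cyclically, $\lambda$ is a line subbundle. The connection induces the \emph{Kodaira--Spencer map}
\[
\theta\colon T_X\longrightarrow\sHom(\lambda,H/\lambda)
\]
between bundles of rank $d$.

Let $\cM\subseteq\cE$ be the summand on which the subfield $F_n\cap K_0$ of $D$ acts through its inclusion into $K_0$. It is linear over $\breve F$, of rank $n$, and $H$ is obtained from it by base change. The operators $\varphi^h$ and $\Pi$ carry $\cM$ to the same summand of $\cE$, so
\[
U\coloneqq\Pi^{-1}\varphi^h
\]
is a $\sigma$-linear Frobenius structure on $\cM$. The next lemma is the usual computation of Drinfeld's period domain, cf.\ \cite[Ch.~1]{RZ}.

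\begin{lem}
\label{lem:fibres}
Let $x$ be a classical point specialising to $y$. Then $(\cM_y,U)$ is isoclinic of slope zero. The line $\lambda_x\subseteq\cM_y^{U=1}\otimes_FK(x)$ lies in no $F$-rational hyperplane.
\end{lem}
\begin{proof}
Let $M\subseteq\cM_y$ be an $\breve F$-subspace stable under $U$ and the monodromy operator $N$, and let $t(M)\in\Z$ be the $\varpi$-adic valuation of the determinant of $U$ on $M$. The $(\varphi,N)$-submodule $M'=\bigoplus_{i=0}^{hn-1}\varphi^iM$ of $\cE_y$ is stable under $D$. Since $\varphi^{hn}=\varpi U^n$, we have
\[
t_N(M')=\dim M+n\,t(M)\;,\qquad t_H(M')=n\dim\bigl(\lambda_x\cap(M\otimes_{\breve F}K(x))\bigr)\;.
\]
Weak admissibility says that $t_N\geq t_H$, with equality for $M=\cM_y$. Thus $t(\cM_y)=0$.

The part $M$ of negative slope is therefore a proper subspace, and it is stable under $N$ because $NU=qUN$. If it were nonzero, then $t(M)\leq-1$ and $t_N(M')<0$, which is impossible. So all slopes vanish, and $N=0$. Finally, a rational hyperplane $M$ has $t_N(M')=n-1$, so that $t_H(M')=0$.
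\end{proof}

\begin{lem}
\label{lem:unitroot}
The $U$-invariants of $\cM$ form a pro-\'etale $F$-local system $\cV$ of rank $n$ on $Y$. Pro-\'etale locally on $Y$, they provide a horizontal basis of $\cM$, and hence of $H$.
\end{lem}
\begin{proof}
Every closed point of $Y$ lifts to a classical point, so $(\cM,U)$ has slope zero everywhere. We work on a chart $\Spf R$. Let $S$ now denote its Breuil ring with scalars extended from $W(k)$ to $\cO_{\breve F}$, let $\sigma$ be the extension of $\varphi^h$ to $S$, and let $M$ be the value of $\cM$. The $p$-adic completion of $S_\infty=\operatorname{colim}_\sigma S$ is the ring of ramified Witt vectors of the perfection of $R/\varpi_K$.

Over a perfect scheme, an isocrystal of slope zero is pro-\'etale locally trivial, see \cite[Thm.~I.2.1]{FS}. This defines $\cV$. After \'etale localisation, $\cV$ contains a lattice, see \cite[\S6.8]{BS}. So we may assume that $M\otimes_S\widehat S_\infty$ has a basis in which the matrix of $U$ lies in $\GL_n(\widehat S_\infty)$.

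This condition on a basis is open, and $S_\infty$ is $p$-torsion-free and henselian along $p$. Hence we may choose the basis in $M\otimes_SS_\infty$. For large $m$, it is then a basis of $\sigma^{m*}M$ in which the matrix of $U$ lies in $\GL_n(S)$. The isomorphism $U^m\colon\sigma^{m*}M\to M$ commutes with $U$, so $M$ itself contains a unit-root lattice. By successive approximation as in \cite[Prop.~4.1.1]{Katz}, this lattice acquires a $U$-invariant basis on a pro-\'etale cover. Invariant sections are horizontal, since $\sigma^*$ is divisible by $p$ on logarithmic differentials.
\end{proof}

Let $\widetilde Y\to Y$ be the $J$-torsor of projective frames of $\cV$. \'Etale locally, it is a disjoint union of profinite \'etale covers, so it lifts uniquely to a $J$-torsor $\widetilde{\fX}\to\fX$. The complete local ring of $\widetilde{\fX}$ at a point over a closed point $y$ is again $R_y$. On the generic fibre of $\widetilde{\fX}$, the bundle $\PP(H)$ is trivialised, and $\lambda$ defines an equivariant \emph{period map} to $\PP^d$ with derivative $\theta$.

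\subsection{Extending the period map}

It turns out that no blow-up is needed to extend the period map to the formal models.

\begin{prop}
\label{prop:extend}
The period map extends uniquely to a $J$-equivariant morphism $f\colon\widetilde{\fX}\to\Om$.
\end{prop}
\begin{proof}
Uniqueness follows from flatness and separatedness, so we may work near a closed point $y$. Choose a frame of $\cV$ and a local generator $s$ of $\lambda$. For a nonzero linear form $\ell$ on $F^n$, the element $\ell(s)\in R_y[\frac1p]$ lies in no maximal ideal by Lemma \ref{lem:fibres}. As $R_y$ is factorial, $\ell(s)$ is a unit of $R_y$ times a Laurent monomial $\mu(\ell)$ in $x_0,\dots,x_r$.

We claim that the monomials $\mu(\ell)$ are totally ordered by divisibility. Suppose that $\mu(\ell)$ and $\mu(\ell')$ are incomparable. Then $(\ell+\ell')(s)$ is a Laurent monomial times $u\alpha+u'\alpha'$, where $u,u'$ are units and $\alpha,\alpha'$ are coprime monomials different from $1$. This sum lies in the maximal ideal and is invertible in $R_y[\frac1p]$, so it is divisible by some $x_j$ with $j\leq r$. This $x_j$ divides neither of $\alpha,\alpha'$, as it cannot divide both. Then $u\alpha=-u'\alpha'$ contradicts unique factorisation in the power series ring $R_y/x_j$, and the claim follows.

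For $\ell'\neq0$, the set $\Lambda(\ell')=\{\ell:\ell(s)\in\mu(\ell')R_y\}$ is an $\cO_F$-module which spans all linear forms and contains no $F$-line, so it is a lattice. By the claim, these lattices form a chain, which is stable under scaling. Refine it to a chamber $\Lambda_\bullet$. If $\ell'\in\Lambda_i\setminus\Lambda_{i+1}$, then $\Lambda(\ell')\supseteq\Lambda_i$, so $\ell(s)/\ell'(s)\in R_y$ for all $\ell\in\Lambda_i$. Thus $\Spf R_y$ maps to the chart of this chamber.

Finally, the chart is defined by finitely many linear forms. The condition that $\ell(s)$ be a unit times $\mu(\ell)$ can be tested modulo a power of $p$ after clearing denominators, so it spreads from $R_y$ to a neighbourhood of the chosen point.
\end{proof}

\begin{defi}
\label{def:mult}
Choose a point of $\widetilde Y$ over a closed point $y$, and a chart containing its image. Since the $z_i$ divide $\varpi$, we can write
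\begin{equation}
\label{eq:monomial}
f^*z_i=u_i\prod_{j=0}^rx_j^{a_{ij}}\;,\qquad u_i\in R_y^\times\;,\quad a_{ij}\in\Z_{\geq0}\;,\quad\sum_{i=0}^da_{ij}=e\;.
\end{equation}
If $y$ is a corner, its \emph{multiplicity} is
\[
m_y\coloneqq\tfrac1e\,\bigl|\det(a_{ij})_{0\leq i,j\leq d}\bigr|=\bigl|\det(a_{ij}-a_{i0})_{1\leq i,j\leq d}\bigr|\;.
\]
\end{defi}

The multiplicity vanishes unless the image of the point is a corner of $\Om_k$, and it does not depend on the choices.

Equivariant line bundles on $\Om$ pull back along $f$, descend to $\fX$ and algebraise. Let $\cA$ be the line bundle on $\cX$ obtained in this way from $\omega$. By the Euler sequence, $\cA|_X=\lambda^n\otimes(\det H)^{-1}$. As $\det H$ is flat, we get
\begin{equation}
\label{eq:degree}
n^d\,\tau(\LL)=(\cA|_X)^d=\sum_C\cA^d\cdot C\;,
\end{equation}
where $C$ runs over the components of $Y$. By (\ref{eq:monomial}), pulling back logarithmic forms defines a morphism $\cA\to\omega_{\cX}$, which restricts to $\det\theta$ on $X$.

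Let $Z$ be a normal proper variety mapping to $Y$. Over $Z$, the torsor $\widetilde Y$ has compact monodromy, so $f$ induces a morphism from a connected finite \'etale cover $Z'$ of $Z$ to some $B_v$. After enlarging $Z'$, the pullbacks of $\cA$ and $\omega$ to $Z'$ agree. In particular, $\cA$ is nef on $Y$, and hence on $X$. For a component $C$, we put
\[
\delta_C\coloneqq\frac{\deg(C'\to B_v)}{\deg(C'\to C)}\;,\qquad\text{so that}\qquad\cA^d\cdot C=\beta\,\delta_C\;.
\]
Here, a morphism which is not surjective has degree zero. We call $C$ \emph{dominant} if $\delta_C>0$.

\section{A mass formula for the Toledo invariant}
\label{sect:mass}

The goal of this section is the following theorem.

\begin{thm}
\label{thm:mass}
Let $\LL$ be a local system of Drinfeld type on $X$. Then
\[
\tau(\LL)=\frac{(q-1)^n}{q^n-1}\cdot\frac1{e^d}\sum_ym_y^2\;,
\]
where $y$ runs over the corners of $Y$. If $K_X$ is ample, then $n^d\tau(\LL)\leq K_X^d$, with equality if and only if $\theta$ is an isomorphism.
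\end{thm}

We first compute the degree of a single component.

\begin{lem}
\label{lem:degree}
Let $C$ be a component of $Y$ such that $C'\to B_v$ sends the generic point into the smooth locus of $\Om_k$. Let $b$ be a corner on $B_v$, and number the coordinates so that $B_v=\{z_0=0\}$ and $C=\{x_0=0\}$. Let $t_1,\dots,t_d>0$ be linearly independent over $\Q$. Then
\[
\deg(C'\to B_v)=\sum m_y\;,
\]
where the sum runs over those corners $y\in C'$ over $b$ for which $(t_1,\dots,t_d)$ lies in the cone spanned by the columns of $(a_{ij})_{1\leq i,j\leq d}$.
\end{lem}
\begin{proof}
We have $a_{i0}=0$ for $i\geq1$, so $m_y=|\det(a_{ij})_{i,j\geq1}|$. If some $m_y$ is nonzero, then $z_1,\dots,z_d$ are algebraically independent on $C'$. So we may assume that $C$ is dominant.

Let $\nu$ be the monomial valuation of $k(B_v)$ at $b$ with $\nu(z_i)=t_i$. An extension $\nu'$ of $\nu$ to $k(C')$ has a centre $y$ over $b$, and $t_i=\sum_ja_{ij}\nu'(x_j)$. As the $t_i$ are independent, $y$ is a corner, the matrix $(a_{ij})_{i,j\geq1}$ is invertible, and the values $\nu'(x_j)$ are independent and determined by the $t_i$. Thus $\nu'$ is a monomial valuation at $y$, with residue field $k$ and ramification index $m_y$. Conversely, each corner in the sum gives such an extension. Finally, the function field $(k(B_v),\nu)$ is defectless, because the rational rank of $\nu$ equals the transcendence degree, see \cite{Kuhlmann}.
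\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
The valuation of the determinant defines a map $J\to\Z/n$ whose kernel preserves the types of the vertices of the building. Both sides of the formula are multiplicative in finite \'etale covers of $\cX$, so we may assume that $\widetilde Y$ is induced from this kernel. Number the $z_i$ according to types. The equations $z_i=0$ then define Cartier divisors
\[
D_i=\sum_Ca_{iC}\,C
\]
on $\cX$. Let $\Delta=\{t\in\R_{\geq0}^n:\sum t_i=1\}$. Sending $C$ to $(a_{iC}/e)_i$ defines a piecewise affine map from the dual complex of $Y$ to $\Delta$. The image $\Delta_y$ of the simplex of a corner $y$ has volume $m_y/e^d$ if $\Delta$ is given volume one. For generic $t\in\Delta$, put
\[
\mu(t)\coloneqq\sum_{y\,:\,t\in\Delta_y}m_y\;.
\]

We claim that $\mu$ is constant. It suffices to show that it does not change when we cross a wall at a generic point $t$ in the interior of $\Delta$. Let $\sum c_it_i=0$ be the equation of the wall. Consider a $(d-1)$-simplex whose image contains $t$, and let $E\subseteq Y$ be the corresponding proper curve. As $t$ is an interior point, every $z_i$ vanishes on $E$. So $f$ contracts the lifts of $E$, and $D_i\cdot E=0$ for all $i$. The divisor $\sum c_iD_i$ has coefficient zero along the $d$ components containing $E$. Hence
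\[
0=\sum_{y\in E}\ \sum_ic_i\,a_{iC_y}\;,
\]
where $y$ runs over the corners on $E$ and $C_y$ is the remaining component through $y$. The absolute value of the inner sum is $m_y$ times a positive constant which depends only on $E$, and its sign records the side of the wall on which $\Delta_y$ lies. So the two sides contribute equally, which proves the claim.

Integrating over $\Delta$ now gives $\mu=e^{-d}\sum_ym_y^2$. On the other hand, take $t$ very close to the $i$-th vertex of $\Delta$. If $t\in\Delta_y$, then exactly one component through $y$ is sent to that vertex. Applying Lemma \ref{lem:degree} to each of the $c$ corners of $B_v$, we find that $\mu=c\sum\delta_C$, summed over the components sent to the $i$-th vertex. Every dominant component is sent to a vertex, so (\ref{eq:degree}) and Lemma \ref{lem:beta} yield
\[
n^d\,\tau(\LL)=\beta\sum_C\delta_C=\frac{n\beta}{c}\,\mu=n^d\,\frac{(q-1)^n}{q^n-1}\,\mu\;.
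\]
This is the mass formula.

Now let $K_X$ be ample. If $\theta$ is an isomorphism, then $\cA|_X\cong\omega_X$ and equality holds. For the remaining assertions, we may assume that $\tau(\LL)>0$, so that some $m_y$ is nonzero. On the tube of $y$, the forms $\dlog u_i$ are exact. Hence the constant term of the Laurent series
\[
\frac{f^*(\dlog z_1\wedge\dots\wedge\dlog z_d)}{\dlog x_1\wedge\dots\wedge\dlog x_d}
\]
is $\pm m_y\neq0$. So $\det\theta$ is nonzero; let $Z$ be its divisor. As $\cA$ is nef, we have
\[
K_X^d-(\cA|_X)^d=Z\cdot\sum_{i=0}^{d-1}K_X^i\cdot\cA^{d-1-i}\geq Z\cdot K_X^{d-1}\;.
\]
The right-hand side is positive unless $Z=0$.
\end{proof}

\section{Uniformisation by Drinfeld's space}
\label{sect:unif}

We now come to the main theorem.

\begin{thm}
\label{thm:unif}
Let $K=\breve F$ and let $\LL$ be a maximal local system of Drinfeld type on $X$. Then there are a discrete, cocompact and torsion-free subgroup $\Gamma\subseteq J$ and an isomorphism $X\cong X_\Gamma$ which identifies $(\PP(H),\nabla,\lambda)$ with the tautological flat projective bundle and its section. Conversely, if $\Gamma\subseteq\SL_n(F)$ is discrete, cocompact and torsion-free, then $X_\Gamma$ carries a maximal local system of Drinfeld type.
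\end{thm}

The converse is a consequence of Drinfeld's work. His universal special formal module on $\Om$ is equivariant for $\SL_n(F)$, so it descends to $\cX_\Gamma$. The dual of its Tate module is of Drinfeld type, and its period map is an isomorphism onto $\Omega$, see \cite{Drinfeld} and \cite[Ch.~3, Ch.~5]{RZ}. In particular, $\theta$ is an isomorphism.

For the rest of this section, we assume that $K=\breve F$ and that $\LL$ is maximal. By Theorem \ref{thm:mass}, the map $\cA\to\omega_{\cX}$ is an isomorphism on $X$. So its divisor $P$ is effective and supported on $Y$.

\begin{lem}
\label{lem:corners}
\begin{enumerate}[label=(\roman*)]
\item At every point of $\widetilde Y$ which is sent to a corner of $\Om_k$, the map $f$ induces an isomorphism of complete local rings.
\item A component $C$ of $Y$ lies in the support of $P$ if and only if it is not dominant. If $C$ is dominant, then $C'\to B_v$ is generically \'etale.
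\end{enumerate}
\end{lem}
\begin{proof}
As $e=1$, each column of the matrix $(a_{ij})$ in (\ref{eq:monomial}) contains a single $1$ and zeros otherwise. Over a corner, none of the $n$ rows vanishes. So $r=d$ and the matrix is a permutation matrix, which proves (i).

Taking $r=0$, we see that $f$ sends smooth points of the special fibre to smooth points. Hence $C$ lies outside the support of $P$ if and only if $C'\to B_v$ is generically \'etale. This fails if $C$ is not dominant. If $C$ is dominant, then the image of $C'$ contains a corner, and it holds by (i).
\end{proof}

\subsection{The canonical model}

Our next aim is to remove the components which are not dominant. We use the following case of a theorem of Witaszek \cite{Witaszek}: a line bundle on a proper $\cO_K$-scheme is semiample if its restrictions to the generic and the special fibre are semiample.

\begin{prop}
\label{prop:contract}
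There is a birational morphism $\pi\colon\cX\to\cZ$ to a normal projective $\cO_K$-scheme such that some power of $\cA$ is the pullback of an ample line bundle. It is an isomorphism on generic fibres, and its exceptional divisors are the components of $Y$ which are not dominant. At each point $z\in\cZ$ of codimension two, $\cZ$ is regular, and $\pi$ is a sequence of blow-ups of closed points over $\Spec\cO_{\cZ,z}$.
\end{prop}
\begin{proof}
We first show that $\cA|_Y$ is semiample. Let $b\in\Om_k$ be a closed point. The sections of $\cO_{\Om_k}$ which vanish on all components not containing $b$ form a coherent ideal with projective support, and $\omega$ is ample on this support. So some power of $\omega$ has a section $s$ on $\Om_k$ which is supported on finitely many components and satisfies $s(b)\neq0$. The stabiliser of $s$ in $J$ is compact open, and the translates of $s$ form a locally finite family. Their elementary symmetric functions are thus $J$-invariant sections of powers of $\omega$, and they do not all vanish at $b$. Pulling back along $f$ and descending to $Y$, we see that $\cA|_Y$ is semiample.

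Since $\cA|_X\cong\omega_X$ is ample, $\cA$ is semiample by Witaszek's theorem. Let $\pi$ be the associated contraction, with $\pi_*\cO_{\cX}=\cO_{\cZ}$. It is an isomorphism on $X$, and it contracts $C$ exactly if $\cA^d\cdot C=0$.

Now localise at $z$, so that $\cX$ becomes a regular scheme of dimension two. If the fibre over $z$ is finite, then $\pi$ is an isomorphism there. Otherwise, the fibre is a curve. By Lemma \ref{lem:corners}, the divisor $P$ is effective and its support is the whole of this curve. Moreover, $\omega_{\cX}\cdot E=P\cdot E$ for each component $E$ of the curve. As the intersection form is negative definite, we have $P^2<0$, so some $E$ satisfies $\omega_{\cX}\cdot E<0$. This is an exceptional curve of the first kind, and it can be contracted to a regular point. The image of $P$ again has the two properties just stated, so we can repeat the argument until the fibre is a point. This is the standard proof that terminal surface singularities are regular, cf.\ \cite[\S2.2]{Kollar}.
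\end{proof}

Let $\cZ^\circ\subseteq\cZ$ be the open subscheme on which $\cZ$ is regular, the fibres of $\pi$ have dimension at most one, and $R^1\pi_*\cO_{\cX}$ vanishes. By Proposition \ref{prop:contract}, the complement of $\cZ^\circ_k$ in $\cZ_k$ has codimension at least two.

\begin{prop}
\label{prop:etale}
Over $\cZ^\circ$, the torsor $\widetilde{\fX}$ descends to a $J$-torsor $\widetilde{\mathfrak Z}$ over the completion of $\cZ^\circ$, and $f$ descends to a morphism $g\colon\widetilde{\mathfrak Z}\to\Om$. At all closed points, $g$ induces isomorphisms of complete local rings.
\end{prop}
\begin{proof}
A reduced geometric fibre of $\pi$ over $\cZ^\circ$ is a point or a connected curve with $H^1(\cO)=0$, i.e.\ a tree of projective lines. So $\widetilde Y$ is trivial on it. Let $J'\subseteq J$ be a compact open subgroup. By proper base change for the \'etale sheaf of sets $\widetilde Y/J'$, the torsor reduces to $J'$ \'etale locally on $\cZ^\circ_k$. The finite quotients of this reduction are trivial on the geometric fibres, so they descend uniquely by \cite[Exp.~IX, \S6]{SGA1}. This gives $\widetilde{\mathfrak Z}$.

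The map $f$ contracts the lifts of the fibres of $\pi$, since $\cA$ has degree zero on them. As $R\pi_*\cO_{\cX}=\cO_{\cZ}$ over $\cZ^\circ$, we also have $\pi_*(\cO_{\cX}/p^m)=\cO_{\cZ}/p^m$ there for every $m$. Hence $f$ descends to a morphism $g$. It contracts no curve of the special fibre, because $\cA$ has positive degree on every curve not contracted by $\pi$.

It follows that $g$ induces a finite homomorphism of complete local rings at each closed point. Both rings are regular of dimension $d+1$ with residue field $k$. The homomorphism is \'etale after inverting $p$, because $\theta$ is an isomorphism. It is \'etale at the generic points of the special fibre by Lemma \ref{lem:corners}(ii). By purity of the branch locus \cite[Exp.~X, \S3]{SGA1}, it is \'etale, and hence an isomorphism.
\end{proof}

In particular, $\cZ^\circ_k$ has normal crossings. We note that $\pi$ is an isomorphism over the generic points of its singular locus: blowing up a crossing point would create a component of multiplicity two, whereas $Y$ is reduced.

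\begin{prop}
\label{prop:components}
Let $C$ be a dominant component. Then $\widetilde Y$ is trivial over $C$, and $f$ maps each lift of $C$ birationally onto a component of $\Om_k$.
\end{prop}
\begin{proof}
Consider $C'\to B_v$, and let $E'\subseteq C'$ be a prime divisor whose image is a divisor. Its image $E\subseteq C$ satisfies $\cA^{d-1}\cdot E>0$. So $\pi(E)$ has codimension one in $\cZ_k$, and its generic point lies in $\cZ^\circ$. The local ring $\cO_{C,E}$ is a local ring of the normalisation of $\cZ^\circ_k$. By Proposition \ref{prop:etale}, the map $C'\to B_v$ is therefore unramified at the generic point of $E'$.

Thus the normalisation of $B_v$ in $k(C')$ is unramified in codimension one over $B_v$. It is \'etale by purity, and $B_v$ is simply connected, so $C'\to B_v$ is birational. In particular, $C'$ is a smooth projective rational variety. Hence it is simply connected by \cite[Exp.~X, \S3]{SGA1}, and $\chi(C',\cO)=1$ by \cite{CR}. Since $\chi(\cO)$ is multiplicative in finite \'etale covers, $C'=C$.
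\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:unif}]
\emph{Step 1: Construction of $\Gamma$.} Let $\cG$ be the graph whose vertices are the lifts to $\widetilde Y$ of the dominant components. Its edges are the prime divisors in these lifts which map onto a divisor $B_v\cap B_w$. Let $\widetilde C$ be a vertex over $v$ and let $w$ be a neighbour of $v$. By Proposition \ref{prop:components}, exactly one prime divisor of $\widetilde C$ maps onto $B_v\cap B_w$. By Proposition \ref{prop:etale} and the remark following it, this divisor lies on exactly one other vertex of $\cG$, and that vertex lies over $w$. So $\cG$ is indeed a graph, and $f$ induces a $J$-equivariant covering map from $\cG$ to the $1$-skeleton of the building.

Consider a chamber containing $v$. As $\widetilde C\to B_v$ is surjective, some point of $\widetilde C$ lies over the corresponding corner. By Lemma \ref{lem:corners}(i), the $n$ components through this point are vertices of $\cG$ and are pairwise adjacent. Hence the boundary of every triangle of the building lifts to a closed path, from any starting point. As the building is simply connected, every connected component $\cG_0$ of $\cG$ maps isomorphically onto the $1$-skeleton.

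Fix $\cG_0$ and let $\Gamma\subseteq J$ be its stabiliser. The group $J$ acts simply transitively on the lifts of each dominant component. So $\Gamma$ acts freely on the vertices of the building, and its orbits correspond to distinct dominant components of $Y$. Thus $\Gamma$ is discrete and cocompact. Adjacent vertices lie over different components of $Y$, since $Y$ has strict normal crossings. So no nontrivial element of $\Gamma$ sends a vertex to itself or to a neighbour. In particular, $\Gamma$ is torsion-free and $\cX_\Gamma$ is defined. Since $\delta_C=1$ for each dominant $C$, equation (\ref{eq:degree}) gives
\begin{equation}
\label{eq:volumes}
K_{X_\Gamma}^d=\beta\cdot\#\{\text{$\Gamma$-orbits of vertices}\}\leq\beta\cdot\#\{\text{dominant components}\}=K_X^d\;.
\end{equation}

\emph{Step 2: An open immersion.} Let $\fU$ be the open formal subscheme of the completion of $\cZ^\circ$ whose special fibre is the union of the components lying under $\cG_0$. This union is open because $\cZ^\circ_k$ has normal crossings, so that components which meet do so along divisors. The lifts in $\cG_0$ agree along these divisors, so they glue to a reduction of $\widetilde{\mathfrak Z}|_{\fU}$ to a $\Gamma$-torsor $\widetilde{\fU}\to\fU$.

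By Proposition \ref{prop:etale}, the map $g\colon\widetilde{\fU}\to\Om$ is \'etale. It is separated, and on special fibres it is bijective on components and birational on each of them. Hence it is an open immersion. Its image contains every point of codimension one of $\Om_k$: such a point is the image of a prime divisor in a vertex of $\cG_0$, and the generic point of that divisor lies over $\cZ^\circ$. Dividing by $\Gamma$, we obtain an open immersion
\[
\fU\hookrightarrow\Gamma\backslash\Om
\]
whose complement has codimension at least two in the special fibre.

\emph{Step 3: Comparison of canonical rings.} Let $m$ be sufficiently divisible. A section of $\cA^m$ on $\cX$ descends to $\cZ$ and restricts to a section of $\omega^m$ on $\fU$. The reductions of $\cX_\Gamma$ modulo powers of $p$ are Cohen--Macaulay, so this section extends uniquely to $\Gamma\backslash\Om$, and then algebraises. After inverting $p$, we obtain a homomorphism of graded rings
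\[
\bigoplus_{j\geq0}H^0(X,\omega_X^{jm})\longrightarrow\bigoplus_{j\geq0}H^0(X_\Gamma,\omega_{X_\Gamma}^{jm})\;.
\]
It is injective, since the generic fibre of $\fU$ is a nonempty open subset of $X^{\an}$. Thus it defines an extension of function fields, of degree $\delta$ say. Comparing the growth of the two rings gives $\delta\,K_X^d\leq K_{X_\Gamma}^d$, so $\delta=1$ by (\ref{eq:volumes}). A birational map between smooth projective varieties with ample canonical bundles is an isomorphism. Hence $X\cong X_\Gamma$, by an isomorphism which extends the open immersion of Step 2 on generic fibres.

Finally, as $\theta$ is an isomorphism, the triple $(\PP(H),\nabla,\lambda)$ amounts to a flat projective connection on $X$. It differs from the tautological projective connection of $X_\Gamma$ by a section of a vector bundle. This section vanishes on the generic fibre of $\fU$, and hence everywhere.
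\end{proof}

\begin{cor}
\label{cor:arith}
Let $K=\breve F$ and $d\geq2$, and assume that $X$ carries a maximal local system of Drinfeld type. Then $X_{\overline K}$ has a finite \'etale cover in common with a connected component of a unitary Shimura variety. In particular, for every embedding $K\hookrightarrow\C$, the manifold $X(\C)$ is the quotient of the unit ball by an arithmetic lattice.
\end{cor}
\begin{proof}
The group $\Gamma$ is a lattice in $\PGL_n(F)$, which has rank $d\geq2$, so it is arithmetic by \cite[Ch.~IX]{Margulis}. That is, there are a number field with a place $v$ whose completion is $F$, and an adjoint group over it which is $\PGL_n$ at $v$ and compact at all archimedean places, such that $\Gamma$ is commensurable with the group of points which are integral away from $v$. The number field is thus totally real, and the group is the projective unitary group of an algebra with an involution of the second kind. For a sufficiently small congruence subgroup $\Gamma'$, the variety $X_{\Gamma',\overline K}$ is a connected component of a unitary Shimura variety of signature $(d,1)$ by \cite{Varshavsky}. The common cover is given by $\Gamma\cap\Gamma'$.
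\end{proof}

\section{Bending over a ramified base}
\label{sect:bend}

In the proof of Theorem \ref{thm:unif}, the hypothesis $e=1$ entered through Lemma \ref{lem:corners}, which forces all multiplicities $m_y$ to be $0$ or $1$. We now show that rigidity is lost once multiplicities equal to $2$ are allowed. Coverings of the kind used here, which combine a finite \'etale cover with a topological one, are studied systematically in \cite{Andre}.

\begin{thm}
\label{thm:bend}
Let $p$ be odd, $d=1$ and $K=\breve F(\sqrt\varpi)$. There are a smooth projective curve $X$ over $K$ with semistable reduction and a maximal local system $\LL$ of Drinfeld type on $X$ with the following property. The connection on $H$ is locally trivial on the Berkovich space of $X$, and its projective monodromy group is a subgroup of $\PGL_2(F)$ which is not discrete. In particular, $\LL$ is not the pullback of Drinfeld's local system under any morphism from $X$ to a curve $X_\Gamma$.
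\end{thm}
\begin{proof}
Choose a discrete, cocompact and torsion-free $\Gamma\subseteq\SL_2(F)$, and let $G$ be the quotient of the tree by $\Gamma$. This is a finite bipartite graph in which every vertex has the even degree $q+1\geq4$. The curve $X_\Gamma$ is covered by wide open subsets $U_v$, one for each vertex of $G$, which overlap in open annuli corresponding to the edges. Each $U_v$ is the complement of $q+1$ closed discs in $\PP^1$.

We first construct a double cover. Choose a simple cycle $Z$ in $G$. If $v$ lies on $Z$, choose a coordinate $t$ on $\PP^1_F$ such that $0$ and $\infty$ lie in the two removed discs belonging to the edges of $Z$, and take the cover of $U_v$ given by $\sqrt t$. For all other $v$, take the split double cover. Every element of $\breve F^\times$ is a square in $K$, and so is every function congruent to $1$. Hence, on the annulus of an edge of $Z$, both adjacent covers are given by the square root of a coordinate, while on all other annuli they are split. So the covers glue to a connected \'etale double cover $X_1\to X_\Gamma$.

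The curve $X_1$ is covered by wide open subsets with good reduction which overlap in annuli, so it has semistable reduction over $K$. In the graph $G_1$ of this covering, the vertices and edges of $Z$ have one preimage and all others have two.

After removing the edges of $Z$ from $G$, all degrees are still even and positive. So there is a path $\gamma$ of positive length, without repeated edges, which starts and ends on $Z$, uses no edge of $Z$, and has no interior vertex on $Z$. Its two lifts $\gamma_1,\gamma_2$ to $G_1$ have the same end points and no edge in common. The loop $\gamma_1\gamma_2^{-1}$ passes through the first edge $\varepsilon$ of $\gamma_1$ exactly once, and its image in $G$ is contractible.

The annulus $A\subseteq X_1$ of $\varepsilon$ maps isomorphically to an annulus in $X_\Gamma$, which we identify with the annulus of an edge of the tree. Choose an element $u\in\SL_2(F)$ of infinite order which fixes this edge. It acts on $A$ and preserves its two ends. Let $X$ be obtained from the same wide open subsets as $X_1$, but with the gluing along $A$ composed with $u$. This is again a smooth proper curve with semistable reduction over $K$, and it has the same genus as $X_1$.

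Drinfeld's local system and its lattice are equivariant for $\SL_2(F)$, so their pullbacks to the wide open subsets glue to a local system $\LL$ on $X$. Locally, the pair $(X,\LL)$ is \'etale over $\Omega$ with Drinfeld's local system. Hence all classical fibres of $\LL$ are crystalline, so that $\LL$ is semistable by \cite{GuoYang}. For the same reason, $\LL$ is of Drinfeld type and $\theta$ is an isomorphism. Thus $\LL$ is maximal.

On each wide open subset, $H$ has a horizontal basis, and the transition matrices lie in $\SL_2(F)$. On $X_1$, the monodromy along $\gamma_1\gamma_2^{-1}$ is trivial. On $X$, it is therefore conjugate to $u^{\pm1}$. This element generates an infinite subgroup of a compact subgroup of $\PGL_2(F)$, so the monodromy group is not discrete.
\end{proof}

\end{document}
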